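\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate]{format=\normalfont}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cI}{\mathscr{I}}
\newcommand{\cJ}{\mathscr{J}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Ex}{\mathrm{Ex}}
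\newcommand{\Mov}{\overline{\mathrm{Mov}}_1}
\newcommand{\BPF}{\mathrm{BPF}_1}
\newcommand{\Asm}{\mathscr{A}_{\mathrm{sm}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Bl}{Bl}

\begin{document}
\title{Smooth curves in the movable cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves that every rational ray in the interior of the movable cone of a smooth complex projective variety is spanned by a smooth irreducible curve with ample normal bundle, and that this curve can be chosen to miss any given subset of codimension two. This answers a question of Boucksom--Demailly--P\u{a}un--Peternell \cite{BDPP}, in the strong form posed by Wu \cite{Wu}. It also shows that the basepoint free cone of curves of Fulger--Lehmann \cite{FL} is always the whole movable cone. The curves are complete intersections on a birational model which, up to codimension two, is a blowup along a smooth curve. The construction needs no finite generation hypothesis, and no hypothesis on the canonical class.
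\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A divisor on a smooth projective variety $X$ is pseudo-effective precisely when it is non-negative on all curves that sweep out $X$ \cite{BDPP}. The curves that this theorem supplies are complete intersections on blowups of $X$, and they say little about how good a curve on $X$ itself can be. All members of such a family may pass many times through the same point, in which case none of them is smooth.

\medskip
This paper shows that such behaviour can always be avoided, without leaving the ray spanned by a given interior class. As a consequence (1) the movable cone is generated by smooth curves with ample normal bundle, (2) it is generated by basepoint free families, and (3) its interior has a description that is parallel to the description of the ample cone by smooth ample divisors.

\subsection{Geometric Setup}\label{subsec:cones}
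Let $X$ be a smooth complex projective variety of dimension $n\geq 3$. On surfaces, the questions below are answered by Bertini's theorem. The \emph{movable cone} $\Mov(X)\subset N_1(X)$ is the closed cone generated by the classes $\mu_*(A_1\cdots A_{n-1})$, where $\mu\colon Y\to X$ is birational and the $A_i$ are ample. By \cite{BDPP}, it is dual to the cone of pseudo-effective divisors. It has the following two subcones.
\begin{enumerate}
\item The cone $\Asm(X)$ is the closed cone generated by smooth irreducible curves with ample normal bundle.
\item The cone $\BPF(X)$, written $\mathrm{BPF}^{n-1}(X)$ in \cite[\S5]{FL}, is the closed cone generated by the general members of those proper families of curves $U\to T$ for which the evaluation map $U\to X$ is flat. The general member of such a family misses any given subset of codimension two.
\end{enumerate}

Boucksom--Demailly--P\u{a}un--Peternell showed that $\Mov(X)$ is generated by curves with nef normal sheaf, and asked whether nef can be replaced by ample \cite[after 2.5]{BDPP}. Wu \cite{Wu} recently proved that it can, provided that singular curves are allowed, and asked whether $\Asm(X)=\Mov(X)$. He established this equality for Mori dream spaces, for varieties with a klt boundary $\Delta$ such that $-(K_X+\Delta)$ is nef, for varieties with suitable actions of abelian varieties, for products with a projective space, and for certain blowups. The equality $\BPF(X)=\Mov(X)$ was proved for Mori dream spaces by Fulger--Lehmann \cite[5.11]{FL}.

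In the first two of Wu's cases, the curves are complete intersections on a small modification of $X$. Such models come from finite generation, which is not available on a general $X$.

\subsection{Absorbing Curves}
Our replacement for finite generation is the following construction. Let $\mu\colon Y\to X$ have exceptional divisor $E$, and let $\Gamma\subset Y$ be cut out by $n-1$ sections of a very ample divisor $L$. The trouble with $\mu(\Gamma)$ is caused by the finite set $\Gamma\cap E$. Through each point of this set we construct a curve of small degree, which follows $\Gamma$ to a prescribed order and meets $E$ nowhere else. Call these \emph{absorbing curves}, and write $R$ for their union.

Suppose that the equations of $\Gamma$ can be altered so that they vanish on $R$, without changing their restrictions to $E$. Then, as in liaison \cite{PS}, the new complete intersection breaks up as $R\cup C$. Since $R$ accounts for all of the intersection with $E$, the residual curve $C$ misses $E$ altogether. Most of the paper is spent on the estimates that make this alteration possible.

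\subsection{Main Results}
The outcome is that a small modification always exists, once $X$ has been blown up along a suitable curve.

\begin{thm}[\ref{thm:main}]\label{thm:intro}
Let $\alpha$ be a rational class in the interior of $\Mov(X)$, and let $\cW$ be a countable collection of closed subsets of $X$ of codimension at least two. Then there exist a closed subset $B\subset X$ of codimension at least two, a projective variety $V$, and a very ample linear system on $V$, with the following properties.
\begin{enumerate}
\item There is an open subset $V^\circ\subset V$, with complement of codimension at least two, which is the blowup of $X\setminus B$ along a smooth, possibly empty or disconnected, curve.
\item The intersection $C$ of $n-1$ very general members of the linear system is a smooth irreducible curve in $V^\circ$, and $C\to X$ is an embedding.
\item The curve $C\subset X$ has ample normal bundle, it misses every member of $\cW$, and its class is a positive multiple of $\alpha$.
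\end{enumerate}
\end{thm}

The proof starts, in \S\ref{sec:fujita}, from a Fujita approximation for which $\Gamma\cap E$ is small, even when its points are weighted by discrepancies. The discrepancies control the degrees of the absorbing curves, which are built in \S\ref{sec:absorbing}. Absorption is then applied twice in \S\ref{sec:model}. The first application only makes the intersection with $E$ vanish numerically. Its effect is that in degree $k$ there remain $O(k^{n-2})$ points to absorb, rather than $O(k^{n-1})$. This leaves enough room for a vanishing theorem, so that the second application is exact.

\subsection{Corollaries}
The first consequence answers the questions in \S\ref{subsec:cones}.

\begin{cor}[\ref{cor:cones}]
There are equalities $\Asm(X)=\BPF(X)=\Mov(X)$.
\end{cor}

Dually, pseudo-effectivity can be tested on smooth complete curves inside any open set whose complement is small.

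\begin{cor}[\ref{cor:psef}]
Let $Z\subset X$ be closed of codimension at least two. A class $D\in N^1(X)$ is pseudo-effective if and only if $D\cdot C\geq 0$ for every smooth irreducible projective curve $C\subset X\setminus Z$ with ample normal bundle.
\end{cor}

Ottem \cite[Theorem 2]{Ottem} proved that a smooth curve with ample normal bundle, which is positive on every prime divisor, has class in the interior of $\Mov(X)$. The main theorem provides the converse.

\begin{cor}[\ref{cor:interior}]
A rational class lies in the interior of $\Mov(X)$ if and only if a positive multiple of it is the class of a smooth irreducible curve that has ample normal bundle and is positive on every prime divisor.
\end{cor}

\subsection*{Conventions}
The ground field is $\C$, and varieties are irreducible. Throughout, $X$ is smooth and projective of dimension $n\geq 3$, $H$ is a fixed very ample divisor on $X$, and $\cW$ is a fixed collection as in \ref{thm:intro}. The spaces $N^1(X)$ and $N_1(X)$ are real, and carry fixed norms. Pullbacks of divisors are usually not indicated.

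\section{Setup and Preliminaries}

This section introduces the birational models on which the curves will be found, fixes the language of generic points, and recalls the results on positivity that are used later.

\subsection{Curve Models}
Let $\mu\colon Y\to X$ be a birational morphism from a smooth projective variety. Its exceptional locus is a reduced divisor $\Ex$. The image $\mu(\Ex)$ has codimension at least two, and $\Ex=\mu^{-1}\mu(\Ex)$. The \emph{discrepancy} of a component of $\Ex$ is its coefficient in $K_{Y/X}$.

If $\sigma\colon Y'\to Y$ is the blowup of a smooth curve $R$, with exceptional divisor $F$, then for any divisor $L$ on $Y$
\begin{equation}\label{eqn:blowup}
K_{Y'}=K_Y+(n-2)F,\qquad \mathbf{R}\sigma_*\cO(-F)=\cI_R,\qquad \sigma_*(L-F)^{n-1}=L^{n-1}-[R].
\end{equation}

\begin{defin}\label{def:model}
A \emph{curve model} is a morphism $\mu\colon Y\to X$ as above, together with a closed subset $B\subset X$ of codimension at least two, such that $E=\mu^{-1}(B)_{\mathrm{red}}$ is a divisor, and over $X\setminus B$ the map $\mu$ is the blowup of a smooth curve that misses every member of $\cW$. The curve may be disconnected, and both it and $B$ may be empty. A $\Q$-divisor $L$ on a curve model
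\begin{enumerate}
\item has \emph{margin} $\delta$ if $L\cdot\Gamma\geq\delta H\cdot\Gamma$ for every irreducible curve $\Gamma\not\subset E$;
\item is \emph{contracting} if it is the pullback of an ample $\Q$-divisor under a morphism $\varphi\colon Y\to V$ onto a projective variety, where $\dim\varphi(E)\leq n-2$ and $\varphi$ restricts to an isomorphism $Y\setminus E\to V\setminus\varphi(E)$.
\end{enumerate}
\end{defin}

The embedding argument in the next result is a special case of \cite[3.1]{Wu}.

\begin{lemma}\label{lem:bertini}
Let $L$ be a contracting divisor on a curve model, and choose $a>0$ so that $aL$ comes from a very ample divisor on $V$. Then the intersection $C$ of $n-1$ very general members of this very ample system is a smooth irreducible curve in $Y\setminus E$, and $\mu$ embeds it in $X$. There it has ample normal bundle, misses every member of $\cW$, and has class $a^{n-1}\mu_*L^{n-1}$.
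\end{lemma}
\begin{proof}
For $W\in\cW$, the map $\mu$ is an isomorphism near $W\setminus B$, so the preimage of $W$ in $Y\setminus E$ has codimension at least two. A very general $C$ misses these countably many sets, and also misses $\varphi(E)$. By Bertini it is smooth and irreducible, and its class is as stated.

The positive dimensional fibres of $Y\setminus E\to X$ form a one-parameter family of copies of $\PP^{n-2}$, and they sweep out a smooth divisor. The curve $C$ is transverse to this divisor, so $\mu|_C$ is an immersion. Pairs of distinct points in a common fibre form a family of dimension at most $2n-3$, whilst each pair imposes $2n-2$ conditions on the equations of $C$. Hence $\mu|_C$ is also injective.

The normal bundle $\cN_{C|Y}=\cO_C(aL)^{\oplus n-1}$ is ample, and $\cN_{C|Y}\to\cN_{C|X}$ is generically an isomorphism. Thus every quotient bundle of $\cN_{C|X}$ has positive degree, and so $\cN_{C|X}$ is ample by \cite{Hartshorne}.
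\end{proof}

\subsection{Generic Points}
The letter $\kk$ always denotes a countable algebraically closed subfield of $\C$, over which $X$, $H$, the members of $\cW$ and all data chosen so far are defined. A complex point of a $\kk$-variety is \emph{generic} if it lies in no proper closed subset defined over $\kk$. Generic points exist, and any two of them are conjugate under $\mathrm{Aut}(\C/\kk)$.

\begin{notation}\label{not:fields}
Points $\lambda_j$ of $\kk$-varieties $T_j$, for $1\leq j\leq q$, are \emph{independent} if $(\lambda_1,\dots,\lambda_q)$ is generic in $\prod T_j$. For $S\subset\{1,\dots,q\}$, write $\kk_S$ for the algebraic closure of $\kk(\lambda_j\mid j\in S)$. If $j\notin S$, then $\lambda_j$ is generic over $\kk_S$.
\end{notation}

\subsection{Volumes}
Besides Kawamata--Viehweg vanishing and Castelnuovo--Mumford regularity, we use the following known results.

\begin{thm}\label{thm:known}
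Let $Y$ be a smooth projective variety of dimension $n$.
\begin{enumerate}
\item\label{known:BFJ} \textnormal{\cite[Theorems A, B]{BFJ}} The function $\vol$ is continuously differentiable on the big cone of $X$. Write $n\alpha_\xi\in N_1(X)$ for its derivative at $\xi$. If $P$ is a big integral divisor and $D$ is a prime divisor, then
\[
\alpha_P\cdot D=\limsup_{m\to\infty}\frac{(n-1)!}{m^{n-1}}\rank\big(\HH^0(X,mP)\to\HH^0(D,mP|_D)\big).
\]
\item\label{known:Siu} \textnormal{\cite[2.2.15, 2.2.33]{Laz}} If $\xi,\zeta\in N^1(Y)$ are nef, then $\vol(\xi-\zeta)\geq\xi^n-n\xi^{n-1}\cdot\zeta$.
\item\label{known:mult} \textnormal{\cite{DEL}, \cite[11.1.8, 11.2.4, 11.2.13]{Laz}} Let $P$ be a big integral divisor on $X$, and let $\cJ_k=\cJ(\|kP\|)$ be the asymptotic multiplier ideal. Then every section of $mkP$ vanishes along $\cJ_k^m$. If $(g-n)H-K_X$ is ample, then $\cJ_k(kP+gH)$ is globally generated.
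\item\label{known:Nak} \textnormal{\cite{Nakamaye}, \cite[10.3.5]{Laz}} Let $Q$ be nef and big on $Y$, and $N$ be ample. For small rational $\varepsilon>0$, the stable base locus of $Q-\varepsilon N$ is the union of the positive dimensional subvarieties $Z$ with $Q^{\dim Z}\cdot Z=0$.
\item\label{known:va} \textnormal{\cite[1.8.23]{Laz}} If $N$ is very ample on $Y$ and $Q$ is a nef integral divisor, then $K_Y+(n+2)N+Q$ is very ample.
\end{enumerate}
\end{thm}

The class $\alpha_\xi$ is homogeneous of degree $n-1$ in $\xi$. The following variational argument is due to Lehmann--Xiao \cite{LX}.

\begin{lemma}\label{lem:dense}
Let $\cU$ be a compact subset of the interior of $\Mov(X)$. Then there is a rational $\delta>0$ such that every point of $\cU$ is a limit of classes $\alpha_P$, where $P$ is a $\Q$-divisor and the stable base locus of $P-\delta H$ has codimension at least two.
\end{lemma}
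\begin{proof}
For $\beta\in\cU$, the pseudo-effective classes $\xi$ with $\beta\cdot\xi=1$ form a compact set, which is bounded independently of $\beta$. Let $\vol$ attain its maximum $v$ on this set at $\xi_0$. Then $v$ is bounded above, and $v\geq H^n/(\beta\cdot H)^n$ is bounded away from zero. On the big cone $\vol(\xi)\leq v(\beta\cdot\xi)^n$, with equality at $\xi_0$, so differentiating gives $\alpha_{\xi_0}=v\beta$. After rescaling each $\xi_0$ and taking the closure, we obtain a compact set $\Xi$ of big classes that is mapped onto $\cU$ by $\xi\mapsto\alpha_\xi$.

The big classes $\xi$ for which $\alpha_\xi$ is in the interior of $\Mov(X)$ form an open set $\Omega\supset\Xi$. Choose $\delta$ so that $\Xi-\delta H\subset\Omega$. If a $\Q$-divisor $P$ is close enough to $\Xi$, then $P-\delta H\in\Omega$, so $\alpha_{P-\delta H}\cdot D>0$ for every prime divisor $D$. By \ref{thm:known}\eqref{known:BFJ}, no such $D$ lies in the stable base locus of $P-\delta H$.
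\end{proof}

\section{Fujita Approximations with Small Discrepancy}\label{sec:fujita}

This section approximates $\alpha_P$ by classes $\mu_*A^{n-1}$ for which $K_{Y/X}\cdot A^{n-1}$ is small. The existence of Fujita approximations of this kind was conjectured by Li \cite{Li}, in connection with K-stability. We claim no priority for the estimate, but give a full proof since we also need to control the margin. The approximations themselves are those of \cite{DEL}.

\subsection{The Approximations}

\begin{setup}\label{setup:fujita}
Let $P$ be an integral divisor and $\delta$ a positive integer, such that the base locus $B$ of $|P-\delta H|$ has codimension at least two. In particular $P$ is big. Fix $g>0$ such that $(g-n)H-K_X$ is ample and some nonzero section of $gH$ vanishes on $B$.

The ideal $\cJ_k=\cJ(\|kP\|)$ is trivial outside $B$. Let $\mu_k\colon Y_k\to X$ be a log resolution of both $\cJ_k$ and $\cI_B$, which is an isomorphism over $X\setminus B$. This is a curve model, with $E=\Ex$. Write $\cJ_k\cO_{Y_k}=\cO(-G_k)$, and set
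\[
A_k=kP+gH-G_k.
\]
By \ref{thm:known}\eqref{known:mult}, the sections of $\cJ_k(kP+gH)$ generate $\cO(A_k)$.
\end{setup}

\begin{lemma}\label{lem:converge}
Under Setup~\textnormal{\ref{setup:fujita}}, the following statements hold.
\begin{enumerate}
\item\label{conv1} $A_k/k$ has margin $\delta$.
\item\label{conv2} $\mu_{k*}(A_k/k)^{n-1}\to\alpha_P$ as $k\to\infty$.
\item\label{conv3} If $D$ is an effective divisor on $X$, with strict transform $D_k\subset Y_k$, then $(\mu_k^*D-D_k)\cdot A_k^{n-1}=o(k^{n-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $H$ is basepoint free, any section of $k(P-\delta H)$ lies in the base ideal of $|kP|$, and so in $\cJ_k$. Hence $|A_k-k\delta H|$ has no base points outside $E$.

\noindent
(2) Put $\beta_k=A_k/k$. By \ref{thm:known}\eqref{known:mult}, multiplication by a section of $mgH$ gives an injection
\begin{equation}\label{eqn:inject}
\HH^0(X,mkP)\hookrightarrow\HH^0(Y_k,mA_k),
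\end{equation}
and so $\beta_k^n\geq\vol(P)$. Given $\gamma\in N^1(X)$, choose $b$ so that $bH\pm\gamma$ and $bH-P-gH$ are nef. Then $bH-\beta_k$ is pseudo-effective, so all intersection numbers between the nef classes $\beta_k$, $H$ and $bH+\gamma$ are bounded independently of $k$. Applying \ref{thm:known}\eqref{known:Siu} to $\beta_k+t(bH+\gamma)$ and $tbH$, for $0<t<1$, gives
\[
\vol(P+\tfrac{g}{k}H+t\gamma)\geq\vol(\beta_k+t\gamma)\geq\vol(P)+nt\,\beta_k^{n-1}\cdot\gamma-b't^2,
\]
where $b'$ is independent of $k$ and $t$. Letting $k\to\infty$ and then $t\to 0$ shows that $\limsup\beta_k^{n-1}\cdot\gamma\leq\alpha_P\cdot\gamma$. The same holds for $-\gamma$, which proves the claim.

\noindent
(3) We may assume that $D$ is prime. In \eqref{eqn:inject}, use a section of $mgH$ that does not vanish on $D$. As $G_k$ is exceptional, the rank of the restriction of $\HH^0(X,mkP)$ to $D$ is then at most $h^0(D_k,mA_k)$. By \ref{thm:known}\eqref{known:BFJ} applied to $kP$,
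\[
\alpha_P\cdot D\leq\beta_k^{n-1}\cdot D_k\leq\beta_k^{n-1}\cdot\mu_k^*D,
\]
and the right hand side tends to $\alpha_P\cdot D$ by \eqref{conv2}.
\end{proof}

\subsection{A Jacobian Estimate}
The discrepancies that matter are bounded by a single divisor on $X$.

\begin{lemma}\label{lem:jacobian}
There is an effective divisor $D$ on $X$, independent of $k$, with the following property. If $E_i\subset Y_k$ is an exceptional prime divisor of discrepancy $e_i$, and $A_k^{n-1}\cdot E_i>0$, then $e_i+1\leq\ord_{E_i}(\mu_k^*D)$.
\end{lemma}
\begin{proof}
Choose nonzero sections $s_1$ of $P$ and $s_2$ of $gH$, where $s_2$ vanishes on $B$. Since $P$ is big, for some $\ell>0$ there is also a nonzero section $s_3$ of $\ell P-K_X-(n+1)gH$. Let $D$ be the divisor of $s_1s_2s_3$.

Write $v=\ord_{E_i}$ and $a=v(\cJ_k)$, where sections of line bundles on $X$ are evaluated using local trivialisations on $X$. The section $u=s_1^ks_2$ of $kP+gH$ satisfies $v(u)>a$, because $s_1^k$ lies in $\cJ_k$ and $\mu_k(E_i)\subset B$. Let $f_1,\dots,f_n$ be general sections of $\cJ_k(kP+gH)$. Then each $v(f_j)=a$, and since $A_k^{n-1}\cdot E_i>0$, the ratios $f_2/f_1,\dots,f_n/f_1$ restrict to algebraically independent functions on $E_i$. Consider the rational section
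\[
\omega=u^n\bigwedge_{j=1}^n d(f_j/u)=f_1^n\,d\log(f_1/u)\wedge\bigwedge_{j=2}^n d(f_j/f_1)
\]
of $K_X+n(kP+gH)$. As $v(f_1/u)\neq 0$, the $n$-form that multiplies $f_1^n$ has a pole of order exactly one along $E_i$. Hence
\begin{equation}\label{eqn:jac}
v(\omega)+e_i=na-1.
\end{equation}

On the other hand, locally on $X$ we have $\omega=\bigwedge_j(df_j-f_j\,d\log u)$, where $d\log u=k\,d\log s_1+d\log s_2$. This expression is at most linear in $d\log u$, so $s_1s_2\omega$ is regular. Thus $w=s_1s_2s_3\omega$ is a section of $mP$, where $m=nk+1+\ell$. By \ref{thm:known}\eqref{known:mult} $w^k$ lies in $\cJ_k^m$, so $v(w)\geq ma/k\geq na$. Together with \eqref{eqn:jac}, this gives $e_i+1\leq v(s_1s_2s_3)$.
\end{proof}

\subsection{Summary}

\begin{prop}\label{prop:fujita}
Let $P$ be a $\Q$-divisor and $\delta>0$ be rational, such that the stable base locus of $P-\delta H$ has codimension at least two. For every $\eta>0$ there is a curve model with $E=\Ex$, and an ample $\Q$-divisor $A$ on it with margin $\delta$, such that
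\[
\|\mu_*A^{n-1}-\alpha_P\|<\eta\qquad\text{and}\qquad\sum_i(e_i+1)\,A^{n-1}\cdot E_i<\eta,
\]
where the $E_i$ are the components of $E$, and the $e_i$ are their discrepancies.
\end{prop}
\begin{proof}
After multiplying $P$ and $\delta$ by the same integer, Setup~\ref{setup:fujita} holds. By \ref{lem:jacobian} and \ref{lem:converge}, for large $k$ the nef divisor $A_k/k$ has margin $\delta$ and satisfies both inequalities. Now add a small ample $\Q$-divisor.
\end{proof}

\section{Absorbing Curves}\label{sec:absorbing}

This section constructs the absorbing curves. In \S\ref{subsec:seshadri} it is shown that a generic union of curves of total degree $d$ costs only about $d^{1/(n-1)}$ copies of $H$ to blow up. Curves with prescribed jets are built in \S\ref{subsec:jets}, and the two are combined in \S\ref{subsec:abssummary}.

Throughout, $\mu\colon Y\to X$ is a birational morphism from a smooth projective variety. For distinct irreducible curves $\Gamma,R\subset Y$, write $i(\Gamma,R)$ for the degree of the divisor that $\cI_R$ cuts out on the normalisation of $\Gamma$.

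\subsection{A Seshadri Estimate}\label{subsec:seshadri}

\begin{setup}\label{setup:generic}
Let $\lambda_1,\dots,\lambda_q$ be independent, as in \ref{not:fields}, and let $M\geq 0$. Let $R_1,\dots,R_q\subset Y$ be disjoint smooth irreducible curves, where $R_j$ is defined over $\kk_{\{j\}}$. Assume that the following conditions hold whenever $j\notin S$.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} $R_j$ lies in no proper closed subset of $Y$ defined over $\kk_S$.
\item\label{G2} Suppose that $\Gamma\not\subset\Ex$ is an irreducible curve, and that $\mu(\Gamma)$ lies in a closed subset of codimension at least two defined over $\kk_S$. Then
\[
i(\Gamma,R_j)\leq M\sum_{p\in R_j\cap\Ex}(\Ex\cdot\Gamma)_p.
\]
\end{enumerate}
Write $R=\bigcup R_j$, and let $F=\sum F_j$ be the exceptional divisor of $\Bl_RY\to Y$.
\end{setup}

\begin{prop}\label{prop:seshadri}
There are constants $c_0$, depending only on $X$ and $H$, and $b$, depending only on $\mu$ and $H$, such that the following holds. Under Setup~\textnormal{\ref{setup:generic}}, every irreducible curve $\Gamma'\subset\Bl_RY$ that does not lie over $\Ex$ satisfies $F\cdot\Gamma'\leq\theta H\cdot\Gamma'$, where
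\[
\theta=c_0(H\cdot R)^{1/(n-1)}+2\max_j(H\cdot R_j)+bM.
\]
\end{prop}
\begin{proof}
We may assume that $q\geq 1$. Set $d_j=H\cdot R_j$. An irreducible curve of degree $d$ in projective space is cut out by cones of degree $d$, scheme-theoretically at its smooth points \cite{Mumford}. Hence $|d_jH-F_j|$ has base points only over $\Ex$, and so
\begin{equation}\label{eqn:single}
F_j\cdot\Gamma'\leq d_jH\cdot\Gamma'.
\end{equation}
As the $F_j$ are disjoint, this settles the case $\Gamma'\subset F$. Otherwise $\Gamma'$ is the strict transform of a curve $\Gamma\subset Y$, and $F_j\cdot\Gamma'=i(\Gamma,R_j)$. Call an index $a$ \emph{essential} if $\mu(\Gamma)$ lies in no closed subset of codimension at least two defined over $\kk_S$, where $S=\{1,\dots,q\}\setminus\{a\}$.

\medskip
\noindent
\emph{Case 1: no index is essential.} By \ref{G2}, $F\cdot\Gamma'\leq M\,\Ex\cdot\Gamma$. Choose $b$ so that $\cI_{\mu(\Ex)}(bH)$ is globally generated. Then $|bH-\Ex|$ has no base points outside $\Ex$, so $\Ex\cdot\Gamma\leq bH\cdot\Gamma$, as required.

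\medskip
\noindent
\emph{Case 2: some index $a$ is essential.} Let $m$ be the least integer with $m^{n-1}\geq 2\,n!\sum d_j$ and $m\geq 1$. Then
\[
h^0(X,mH)>m^n/n!\geq\textstyle\sum_j(md_j+1)\geq h^0(R,mH).
\]
So for every $S$, some member of $|mH|$ defined over $\kk_S$ contains $\mu(R_j)$ for all $j\in S$. Discard those of its components that contain none of these curves, and call the result $D_S$. The classes $\xi$ for which both $\xi$ and $H-\xi$ are pseudo-effective form a compact set. Hence there is a constant $c_1$, depending only on $X$ and $H$, such that $c_1mH-D_S$ is nef. If $\mu(\Gamma)\not\subset D_S$, it follows that
\begin{equation}\label{eqn:batch}
\sum_{j\in S}i(\Gamma,R_j)\leq D_S\cdot\Gamma\leq c_1mH\cdot\Gamma.
\end{equation}

We claim that $\mu(\Gamma)\not\subset D_S$ for some $S$ that omits at most two indices. Take first $S=\{1,\dots,q\}\setminus\{a\}$, and suppose that $\mu(\Gamma)$ lies in a component $Z$ of $D_S$. By construction $Z$ contains $\mu(R_{a'})$ for some $a'\in S$. Put $S'=S\setminus\{a'\}$. By \ref{G1} $D_{S'}$ does not contain $\mu(R_{a'})$, and so it does not contain $Z$. Thus $Z\cap D_{S'}$ has codimension at least two, and it is defined over $\kk_S$. Since $a$ is essential, $\mu(\Gamma)\not\subset D_{S'}$. This proves the claim.

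The result follows by adding \eqref{eqn:batch} to \eqref{eqn:single} for the omitted indices.
\end{proof}

\subsection{Curves with Prescribed Jets}\label{subsec:jets}
The discrepancy enters through the following form of Newton's lemma, which is familiar from \cite[3.4]{DL}.

\begin{lemma}\label{lem:newton}
Let $\gamma$ be a formal arc in $Y$ along which $K_{Y/X}$ has order $e$, and let $r>2e$. Then every formal arc $\beta$ in $X$ with $\beta\equiv\mu\gamma\bmod t^r$ lifts to an arc in $Y$ that is congruent to $\gamma$ modulo $t^{r-e}$.
\end{lemma}
\begin{proof}
Work in formal coordinates, and let $J$ be the Jacobian matrix of $\mu$ along $\gamma$. Then $t^eJ^{-1}$ has entries in $\C[\![t]\!]$. Write $\beta=\mu\gamma+t^rz$ and
\[
\mu(\gamma+t^{r-e}w)=\mu\gamma+t^{r-e}Jw+t^{2r-2e}\Phi(t,w),
\]
where $\Phi$ has entries in $\C[w][\![t]\!]$. The equation to be solved is $w=t^eJ^{-1}(z-t^{r-2e}\Phi(t,w))$. The right hand side is a $t$-adic contraction of $\C[\![t]\!]^n$, so there is a solution.
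\end{proof}

Fix a smooth point $p$ of $\Ex$, on a component of discrepancy $e$, and set $x=\mu(p)$. Choose local parameters $t$ and $y=(y_1,\dots,y_{n-1})$ at $p$, where $t$ defines $\Ex$. Fix $M\geq 1$, and a vector $\rho(t)$ of $n-1$ polynomials of degree less than $M$, with $\rho(0)=0$. Set $r=2e+M+1$.

For $c\in\C^{n-1}$, consider the arc $\gamma_c(t)=(t,\rho(t)+ct^M)$ in $Y$. Let $\zeta_c\subset\PP^1\times X$ be the graph of $\mu\gamma_c\bmod t^r$, which is a scheme of length $r$ supported at $(0,x)$. Write $\cO(a,1)=\cO_{\PP^1}(a)\boxtimes\cO_X(H)$. Let $T$ be the space of pairs consisting of $c\in\C^{n-1}$ and an $n$-tuple of sections of $\cI_{\zeta_c}(r+1,1)$. Since $\zeta_c$ always imposes exactly $r$ conditions, $T$ is a vector bundle over $\C^{n-1}$.

\begin{lemma}\label{lem:onecurve}
A generic point $\lambda\in T$ determines a smooth irreducible curve $R\subset Y$ with the following properties, where $\kk$ is any field over which $\lambda$ is generic.
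\begin{enumerate}
\item\label{one1} $R\cap\Ex=\{p\}$, and formally near $p$ the curve $R$ is a graph $y=\rho(t)+ct^M+O(t^{M+1})$.
\item\label{one2} $H\cdot R\leq 3nH^n(e+M)$.
\item\label{one3} If $Z\subset X$ is closed of codimension at least two and is defined over $\kk$, then $\mu(R)\cap Z\subset\{x\}$.
\item\label{one4} Suppose that an irreducible curve $\Gamma\not\subset\Ex$ has a branch at $p$ on which $\ord\cI_R>M\ord t$. Then $\Gamma$ lies in no proper closed subset of $Y$ defined over $\kk$. This applies in particular to $\Gamma=R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x_0,\dots,x_s$ be a basis of $\HH^0(X,H)$ with $x_0(x)\neq 0$, and let $z_i(t)$ be the polynomial of degree less than $r$ that agrees with $x_i/x_0$ on $\zeta_c$. The sections $t^rx_i$ and $x_i-z_i(t)x_0$ generate $\cI_{\zeta_c}(r,1)$. Hence $\cI_{\zeta_c}(r+1,1)$ is globally generated, and its sections separate all length two subschemes of $\PP^1\times\{x'\}$, for $x'\neq x$.

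Let $\widetilde R\subset\PP^1\times X$ be the zero scheme of the $n$ sections given by $\lambda$. Away from $(0,x)$ it is a smooth curve, by Bertini. At $(0,x)$ the differentials of the sections are independent along $\{0\}\times X$, so there $\widetilde R$ is the graph of an arc $\beta$ in $X$. Since $\zeta_c\subset\widetilde R$, we have $\beta\equiv\mu\gamma_c\bmod t^r$.

If $Z$ is as in \eqref{one3}, then $\PP^1\times Z$ has dimension at most $n-1$, so $\widetilde R$ can meet it only at $(0,x)$. This applies to $Z=\mu(\Ex)$. The length two subschemes of the fibres $\PP^1\times\{x'\}$ with $x'\neq x$ form a family of dimension $n+2$, and each imposes $2n>n+2$ conditions. So $\widetilde R\to X$ is an injective immersion away from $(0,x)$.

The component of $\widetilde R$ through $(0,x)$ lifts to $Y$. By \ref{lem:newton} the lift is congruent to $\gamma_c$ modulo $t^{M+1}$, so it is also an immersion at $(0,x)$, which it sends to $p$. The lift is therefore an embedding. Its image $R$ satisfies \eqref{one1} and \eqref{one3}. Further $H\cdot R\leq H\cdot\widetilde R=n(r+1)H^n$, which gives \eqref{one2}.

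For \eqref{one4}, let $h$ be a nonzero function near $p$ that is defined over $\kk$. Substituting $y=\rho(t)+t^My'$ gives
\[
h=t^a\big(h_0(y')+th_1(y')+t^2h_2(y')+\cdots\big),
\]
where the $h_i\in\kk[y']$ are polynomials and $h_0\neq 0$. On the given branch $t$ is not identically zero, and by \eqref{one1} $y'$ is regular, with value $c$ at $p$. As $c$ is generic, $h_0(c)\neq 0$. Hence $h$ does not vanish on $\Gamma$.
\end{proof}

\subsection{Summary}\label{subsec:abssummary}
It is important below that the constant $c_X$ does not depend on $Y$.

\begin{thm}\label{thm:absorb}
There are constants $c_X$, depending only on $X$ and $H$, and $c_Y$, depending only on $\mu$ and $H$, such that the following holds. Let $\Gamma_0\subset Y$ be a smooth curve, and let $p_1,\dots,p_q$ be distinct smooth points of $\Ex$ at which $\Gamma_0$ meets $\Ex$ transversely. Let $e_j$ be the discrepancy of the component through $p_j$, let $M\geq 1$, and set $\Delta=\sum_j(e_j+M)$. Then there is a smooth curve $R\subset Y$ with the following properties.
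\begin{enumerate}
\item\label{abs1} $R$ meets $\Ex$ transversely, exactly in the points $p_j$. Near these points, $R$ and $\Gamma_0$ have the same scheme-theoretic intersection with the divisor $M\,\Ex$.
\item\label{abs2} $\mu(R\setminus\Ex)$ misses every member of $\cW$.
\item\label{abs3} $\|\mu_*[R]\|\leq c_X\Delta$.
\item\label{abs4} Every irreducible curve $\Gamma'\subset\Bl_RY$ that does not lie over $\Ex$ satisfies $F\cdot\Gamma'\leq\theta H\cdot\Gamma'$, where $\theta=c_X\Delta^{1/(n-1)}+c_YM$.
\end{enumerate}
\end{thm}
\begin{proof}
At each $p_j$, write $\Gamma_0$ formally as a graph over the $t$-axis, and let $\rho_j$ be its truncation modulo $t^M$. Choose independent points of the corresponding spaces $T_j$, and let $R_j$ be the curves given by \ref{lem:onecurve}. Since $n\geq 3$, we may apply \ref{lem:onecurve}\eqref{one3} to $R_j$ and $Z=\mu(R_i)$, for $i\neq j$. This shows that $R_i$ and $R_j$ can meet only on $\Ex$, and so they are disjoint.

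Set $R=\bigcup R_j$. Parts \eqref{abs1}--\eqref{abs3} follow from \ref{lem:onecurve}\eqref{one1}--\eqref{one3}, since the norm of an effective curve class on $X$ is bounded by a fixed multiple of its degree. Condition \ref{G1} holds by \ref{lem:onecurve}\eqref{one4}. A curve $\Gamma$ as in \ref{G2} can meet $R_j$ only at $p_j$, by \ref{lem:onecurve}\eqref{one3}, and each of its branches there satisfies $\ord\cI_{R_j}\leq M\ord t$, by \ref{lem:onecurve}\eqref{one4}. So \ref{G2} holds as well, and \eqref{abs4} follows from \ref{prop:seshadri} and \ref{lem:onecurve}\eqref{one2}.
\end{proof}

\begin{remark}\label{rem:stillmodel}
If $Y$ is a curve model and all $p_j$ lie in $E$, then by \eqref{abs1} and \eqref{abs2} $\Bl_RY$ is again a curve model, with the same $B$.
\end{remark}

\section{Constructing the Model}\label{sec:model}

This section proves the main theorem. The intersection with $E$ is removed numerically in \S\ref{subsec:numerical}. The points that remain are studied in \S\ref{subsec:points} and absorbed in \S\ref{subsec:exact}, and the class is then corrected in \S\ref{subsec:correct}.

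\subsection{Numerical Absorption}\label{subsec:numerical}

\begin{prop}\label{prop:numerical}
Let $P$ and $\delta$ be as in \textnormal{\ref{prop:fujita}}. Then $\alpha_P$ is a limit of classes $\mu_*Q^{n-1}$, where $Q$ is a $\Q$-divisor on a curve model with the following properties.
\begin{enumerate}
\item\label{num1} $Q$ is nef, and has margin $\delta/2$.
\item\label{num2} The restriction to $E$ of some positive multiple of $Q$ is generated by $n-1$ sections.
\item\label{num3} $Q-E^\sharp$ is ample for some effective $\Q$-divisor $E^\sharp$ with support $E$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $\eta>0$ with $c_X\eta^{1/(n-1)}<\delta/2$, and take $\mu\colon Y\to X$ and $A$ from \ref{prop:fujita}. For $s$ large and divisible, let $\Gamma_0$ be cut out by general sections $f_1,\dots,f_{n-1}$ of $sA$. Apply \ref{thm:absorb} to all the points of $\Gamma_0\cap E$, with $M=1$. There are $s^{n-1}A^{n-1}\cdot E_i$ such points on $E_i$, so $\Delta<\eta s^{n-1}$. Thus $\theta\leq s\delta/2$ once $s$ is large.

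Let $Y_1=\Bl_RY$, write $E_1\subset Y_1$ for the preimage of $E$, and set $Q=A-F/s$. By \eqref{eqn:blowup} and \ref{thm:absorb}\eqref{abs3}, the pushforward of $Q^{n-1}$ to $X$ is within $(1+c_X)\eta$ of $\alpha_P$.

Since $\cI_R\cO_E=\cI_{\Gamma_0}\cO_E$, the restrictions $f_i|_E$ induce sections that generate $\cO_{E_1}(sQ)$. This proves \eqref{num2}, and shows that $Q$ is non-negative on curves in $E_1$. For an irreducible curve $\Gamma\not\subset E_1$, we have
\begin{equation}\label{eqn:half}
\tfrac{1}{s}F\cdot\Gamma\leq\tfrac{\delta}{2}H\cdot\Gamma\leq\tfrac12A\cdot\Gamma
\end{equation}
by \ref{thm:absorb}\eqref{abs4} and the margin of $A$. This proves \eqref{num1}.

For small $\varepsilon>0$, the divisor $N=\frac12(A-\varepsilon F)$ is ample on $Y_1$, and by \eqref{eqn:half} $Q-N$ is non-negative on all curves not in $E_1$. Let $Z\not\subset E_1$ be a subvariety of dimension $d\geq 1$. General complete intersection curves in $Z$ have no component in $E_1$, so $(Q-N)\cdot\xi_1\cdots\xi_{d-1}\cdot Z\geq 0$ for all ample classes $\xi_i$, and so for all nef ones. Hence
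\[
Q^d\cdot Z\geq N\cdot Q^{d-1}\cdot Z\geq\dots\geq N^d\cdot Z>0.
\]
In particular $Q$ is big, and by \ref{thm:known}\eqref{known:Nak} some multiple of $Q-\varepsilon'N$ has base locus in $E_1$, for some $\varepsilon'>0$. Principalise its base ideal by a sequence $Y_2\to Y_1$ of blowups with smooth centres over $E_1$. This is again a curve model, and \eqref{num1} and \eqref{num2} persist.

On $Y_2$, the divisor $Q$ is the sum of $\varepsilon'N$, a nef divisor, and an effective divisor that lies over $E_1$. The pullback of $N$ becomes ample after subtracting a suitable effective $\Q$-divisor that is exceptional over $Y_1$. It stays ample after subtracting a further small multiple of the whole preimage of $E_1$. This gives \eqref{num3} on $Y_2$. Finally, let $\eta\to 0$.
\end{proof}

\subsection{The Remaining Points}\label{subsec:points}
Multiplying the divisor $Q$ of \ref{prop:numerical} by a large and divisible integer leads to the following situation.

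\begin{setup}\label{setup:exact}
$Q$ is a nef integral divisor on a curve model $Y$, and $\cO_E(Q)$ is generated by $n-1$ sections. Further $Q=N+E^\sharp$, where $E^\sharp$ is effective with support $E$, the divisor $N$ is very ample, and $N-E_i$ is ample for every component $E_i$ of $E$.

For large $k$, set $L=K_Y+(n+2)N+kQ$, which is very ample by \ref{thm:known}\eqref{known:va}. Let $f=(f_1,\dots,f_{n-1})$ be a generic point of $\HH^0(Y,L)^{n-1}$. It cuts out a smooth curve $\Gamma_0$, which meets $\Ex$ transversely at smooth points of $\Ex$. Set $\Sigma=\Gamma_0\cap E$. Implied constants may depend on everything except $k$.
\end{setup}

Since $\Sigma$ is cut out in degree $k$, the next result is clear with $\tau=O(k)$. What is needed later is that $\tau=o(k)$. The proof reduces to a standard bound for generic points; compare \cite{Kuchle}.

\begin{lemma}\label{lem:points}
Under Setup~\textnormal{\ref{setup:exact}}, $|\Sigma|=O(k^{n-2})$, and there is a positive integer $\tau=O(k^{(n-2)/(n-1)})$ such that every irreducible curve $\Gamma\subset E$ satisfies
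\[
\sum_{p\in\Sigma}\mult_p\Gamma\leq\tau N\cdot\Gamma.
\]
\end{lemma}
\begin{proof}
It suffices to treat one component $E_i$, and the set $\Sigma_i=\Sigma\cap E_i$. After a finite linear projection, there is a surjection $\psi\colon E_i\to\PP^\nu$ with $\nu\leq n-2$ and $\psi^*\cO(1)=\cO_{E_i}(Q)$. Hence $|\Sigma_i|=L^{n-1}\cdot E_i=O(k^\nu)$. Set $h=\lfloor k/(2n)\rfloor^\nu$, so that $|\Sigma_i|/h$ is bounded. Call a set of $h$ points of $E_i$ \emph{good} if its points are independent over $\kk$, where $\kk$ is chosen before $f$.

\medskip
\noindent
\textbf{Claim A.} The set $\Sigma_i$ contains a good subset.

Take a product grid of side $\lfloor k/(2n)\rfloor$ in $\C^\nu\subset\PP^\nu$. After a general translation, there is a smooth point of $E_i$ over each of its $h$ points. The square of a Lagrange polynomial has degree at most $k$, is nonzero at one grid point, and vanishes doubly at the others. Multiply the pullbacks of these squares by sections of the very ample divisor $K_Y+(n+2)N$. This shows that sections of $L|_{E_i}$ can be given arbitrary $1$-jets at the $h$ chosen points. These sections lift to $Y$, since $\HH^1(Y,L-E_i)=0$ by Kodaira vanishing.

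This property of $h$ points is open, so it also holds for independent points $p_1,\dots,p_h$ of $E_i$. The tuples in $\HH^0(Y,L)^{n-1}$ that vanish at all $p_a$ then form a subspace of codimension $h(n-1)$. Let $f'$ be generic in this subspace, over the field of the $p_a$. Each $p_a$ is a transverse zero of $f'|_{E_i}$, and so is algebraic over $\kk(f')$. The transcendence degree of $\kk(f')$ is therefore $h\dim E_i$ plus the dimension of the subspace, which is $(n-1)h^0(Y,L)$. Hence $f'$ is generic over $\kk$. It is thus conjugate to $f$, which proves Claim A.

\medskip
\noindent
\textbf{Claim B.} If $\Sigma'$ is good, then $\sum_{p\in\Sigma'}\mult_p\Gamma\leq(m+1)N\cdot\Gamma$ for all irreducible curves $\Gamma\subset E_i$, where $m$ is the least positive integer with $m^{n-1}\geq(n-1)!\,h$.

We may assume that $\Gamma$ contains some $p\in\Sigma'$. Since $h^0(E_i,mN)\geq h$, there is a nonzero section of $mN|_{E_i}$ that vanishes on $\Sigma'\setminus\{p\}$ and is defined over the field of these points. It does not vanish at $p$, and so does not vanish on $\Gamma$. The other points thus contribute at most $mN\cdot\Gamma$, whilst $\mult_p\Gamma\leq N\cdot\Gamma$. This proves Claim B.

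\medskip
The pairs $(f',p)$ with $p\in E_i$ and $f'(p)=0$ form a vector bundle over $E_i$, of total dimension $(n-1)h^0(Y,L)$. For every $p\in\Sigma_i$, the pair $(f,p)$ is a generic point of this variety. Hence $\mathrm{Aut}(\C/\kk(f))$ acts transitively on $\Sigma_i$. It preserves goodness, so all points of $\Sigma_i$ lie in the same number of good subsets of $\Sigma_i$, and this number is positive by Claim A. Averaging Claim B over these subsets gives
\[
\sum_{p\in\Sigma_i}\mult_p\Gamma\leq\frac{|\Sigma_i|}{h}(m+1)N\cdot\Gamma,
\]
and $m=O(k^{(n-2)/(n-1)})$.
\end{proof}

\subsection{Exact Absorption}\label{subsec:exact}

\begin{prop}\label{prop:exact}
Let $P$ and $\delta$ be as in \textnormal{\ref{prop:fujita}}. Then $\alpha_P$ is a limit of classes $\mu_*(L')^{n-1}$, where $L'$ is a contracting divisor with margin $\delta/4$ on a curve model.
\end{prop}
\begin{proof}
By \ref{prop:numerical} and homogeneity, we may work under Setup~\ref{setup:exact}. It is enough to approximate $\mu_*Q^{n-1}$, using contracting divisors that have at least half the margin of $Q$.

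With $\tau$ as in \ref{lem:points}, set $m=(n-1)\tau$ and $T=mE^\sharp$. Let $M\geq 1$ be the least integer that bounds the coefficients of $T$. Apply \ref{thm:absorb} to $\Gamma_0$, the points of $\Sigma$, and $M$. By \ref{lem:points},
\begin{equation}\label{eqn:small}
m=o(k),\qquad M=o(k),\qquad\Delta=O(k^{n-2}M)=o(k^{n-1}),\qquad\theta=o(k).
\end{equation}
Let $\mu'\colon Y'=\Bl_RY\to X$ be the resulting curve model, write $E'$ for the preimage of $E$, and set $L'=L-F$. We will show that $L'/k$ has the required properties when $k$ is large.

\medskip
\noindent
\textbf{Claim C.} The divisor $(k-m)Q+mN-(n-1)F$ is nef on $Y'$.

Let $\Gamma\subset Y'$ be an irreducible curve. Suppose first that $\Gamma\subset E'$. Either $\Gamma$ is contracted in $Y$, and $F\cdot\Gamma<0$, or it is the strict transform of a curve in $E$. In the second case, $F\cdot\Gamma$ is the sum of the multiplicities of that curve at the points of $\Sigma$, because $\cI_R\cO_E$ is the ideal of $\Sigma$. In both cases $(n-1)F\cdot\Gamma\leq mN\cdot\Gamma$, by \ref{lem:points}.

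If instead $\Gamma\not\subset E'$, then
\begin{equation}\label{eqn:outside}
F\cdot\Gamma\leq\tfrac{k}{2n}\,Q\cdot\Gamma.
\end{equation}
Indeed, if $\Gamma$ lies over $\Ex$, then it lies over a component that $R$ does not meet, and so $F\cdot\Gamma=0$. Otherwise $F\cdot\Gamma\leq\theta H\cdot\Gamma$. Now $\frac{k}{2n}N-\theta H$ is ample on $Y$ by \eqref{eqn:small}, and $N\cdot\Gamma\leq Q\cdot\Gamma$, which gives \eqref{eqn:outside}. Since $m\leq k/2$ for large $k$, Claim C follows.

\medskip
By \eqref{eqn:blowup}, for $0\leq a\leq n+1$ we may write
\[
L'-T-aN=K_{Y'}+\big((k-m)Q+mN-(n-1)F\big)+(n+2-a)N.
\]
Kawamata--Viehweg vanishing on $Y'$ then gives
\begin{equation}\label{eqn:vanish}
\HH^i\big(Y,\cI_R(L-T-aN)\big)=0\qquad\text{for all }i>0\text{ and }0\leq a\leq n+1.
\end{equation}
This has two consequences.

First, $\cI_R(L-T-N)$ is $0$-regular with respect to $N$, and so is globally generated. Hence $L'-T$ is very ample on $Y'$.

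Second, $\cI_R\cO_T=\cI_{\Gamma_0}\cO_T$ by \ref{thm:absorb}\eqref{abs1}. As no component of $R$ lies in $T$, there is an exact sequence
\[
0\to\cI_R(L-T)\to\cI_R(L)\to\cI_{\Gamma_0}\cO_T(L)\to 0.
\]
The sections $f_i|_T$ generate the last sheaf, and by \eqref{eqn:vanish} they lift to sections $g_1,\dots,g_{n-1}$ of $\cI_R(L)$. By Nakayama's lemma these generate $\cI_R(L)$ along $E$. Viewed as sections of $L'$, they therefore have no common zero on $E'$.

\medskip
Together, these two facts show that $|L'|$ is basepoint free. Let $\varphi\colon Y'\to V$ be the morphism onto its image. The subsystem $T+|L'-T|$ has base locus exactly $E'$, and it embeds $Y'\setminus E'$. Hence $\varphi$ maps $Y'\setminus E'$ isomorphically onto $V\setminus\varphi(E')$. The projective set $\varphi(E')$ misses the intersection of the $n-1$ hyperplanes $g_i=0$, so it has dimension at most $n-2$. Thus $L'$ is contracting.

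By \eqref{eqn:outside}, $L'\cdot\Gamma\geq\frac{k}{2}Q\cdot\Gamma$ for all $\Gamma\not\subset E'$, which gives the margin of $L'/k$. Lastly, by \eqref{eqn:blowup}, \ref{thm:absorb}\eqref{abs3} and \eqref{eqn:small},
\[
\mu'_*(L'/k)^{n-1}=\mu_*(L/k)^{n-1}-k^{1-n}\mu_*[R]\longrightarrow\mu_*Q^{n-1}.\qedhere
\]
\end{proof}

\subsection{Correcting the Class}\label{subsec:correct}
The margin in \ref{prop:exact} does not degenerate as the approximation improves. This makes it possible to remove the error.

\begin{prop}\label{prop:correct}
Every rational class $\alpha$ in the interior of $\Mov(X)$ equals $\mu_*L^{n-1}$, for some contracting divisor $L$ on some curve model.
\end{prop}
\begin{proof}
Choose a compact neighbourhood $\cU$ of $\alpha$ in the interior of $\Mov(X)$, and take $\delta$ from \ref{lem:dense}. Choose very ample divisors $H_i$ that form a basis of $N^1(X)$. By the Hodge index theorem, the classes $\gamma_i=H^{n-2}\cdot H_i$ form a basis of $N_1(X)$. Let $\cK$ be the set of those $\beta=\sum b_i\gamma_i$ such that all $b_i>0$, the class $\alpha+\beta$ is in the interior of $\cU$, and
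\[
c_0(H\cdot\beta)^{1/(n-1)}<\delta/8.
\]
This set is open and nonempty. So by \ref{lem:dense} and \ref{prop:exact}, there is a contracting divisor $L$ with margin $\delta/4$, on a curve model $Y$, such that $\mu_*L^{n-1}=\alpha+\beta$ for some $\beta=\sum b_i\gamma_i\in\cK$. The $b_i$ are rational.

Let $s$ be large and divisible. For each $i$, take $s^{n-1}b_i$ complete intersection curves of type $(H,\dots,H,H_i)$ in $X$, with all of the defining equations independent. These curves are smooth, irreducible and disjoint, and they miss $\mu(\Ex)$ and every member of $\cW$. Viewed in $Y$, they satisfy Setup~\ref{setup:generic} with $M=0$. Their union $R$ has class $s^{n-1}\beta$ in $X$, and their individual degrees are bounded. Hence the number $\theta$ in \ref{prop:seshadri} is at most $s\delta/8$ when $s$ is large.

By the margin of $L$, it follows that $L-2F/s$ is non-negative on curves in $\Bl_RY$ that do not lie over $\Ex$. The remaining curves miss $F$, so $L-2F/s$ is nef.

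Now $\Bl_RY$ is a curve model. Since $R$ misses $E$, the morphism $\varphi\colon Y\to V$ induces $\Bl_RY\to\Bl_RV$, and both $L$ and $F$ are pulled back from $\Bl_RV$. On that variety $L-2F/s$ is nef, and $L-\varepsilon F$ is ample for small $\varepsilon>0$, so $L-F/s$ is ample. Thus $L-F/s$ is contracting on $\Bl_RY$. By \eqref{eqn:blowup}, its $(n-1)$st power pushes forward to $(\alpha+\beta)-\beta=\alpha$.
\end{proof}

\subsection{Summary}
We can now record the result that was announced in \ref{thm:intro}, where $V^\circ=V\setminus\varphi(E)\cong Y\setminus E$.

\begin{thm}\label{thm:main}
Let $\alpha$ be a rational class in the interior of $\Mov(X)$. Then there is a curve model $Y$, a morphism $\varphi\colon Y\to V$ as in \textnormal{\ref{def:model}}, and a very ample linear system on $V$, such that the intersection $C$ of $n-1$ very general members has the following properties.
\begin{enumerate}
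\item $C$ is a smooth irreducible curve in $V\setminus\varphi(E)$, and it embeds in $X$.
\item $C\subset X$ has ample normal bundle, it misses every member of $\cW$, and its class is a positive multiple of $\alpha$.
\end{enumerate}
\end{thm}
\begin{proof}
Combine \ref{prop:correct} with \ref{lem:bertini}.
\end{proof}

\section{Corollaries}

This section uses the freedom in the choice of $\cW$ to place the curves of \ref{thm:main} in flat families, and then deduces the statements about cones.

\subsection{Basepoint Free Families}

\begin{cor}\label{cor:flat}
Let $\alpha$ be a rational class in the interior of $\Mov(X)$. Then there is a smooth quasi-projective variety $T$, and a smooth projective family $U\subset T\times X$ of irreducible curves over $T$, such that $U\to X$ is flat. Every member has ample normal bundle, and its class is a positive multiple of $\alpha$.
\end{cor}
\begin{proof}
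Choose $\kk$ over which $X$ and $H$ are defined. Apply \ref{thm:main} to the countable collection $\cW$ of all closed subsets of codimension at least two that are defined over this field, and let $C$ be the resulting curve. Let $T$ be the smallest closed subvariety of the Hilbert scheme that is defined over $\kk$ and contains $[C]$. Then $[C]$ is a generic point of $T$. After shrinking $T$ over $\kk$, we may thus assume that $T$ is smooth, and that all members are smooth and irreducible with ample normal bundle. The total space $U$ is then smooth and irreducible.

The map $U\to X$ is dominant. If not, then $C$ lies in a prime divisor defined over $\kk$. It then meets a hyperplane section of this divisor that is defined over $\kk$, and such a section belongs to $\cW$.

Let $Z\subset X$ be the closure of the set of points over which the fibre has dimension greater than $\dim U-n$. Since $U$ is irreducible, $Z$ has codimension at least two, and so $Z\in\cW$. Hence $C$ misses $Z$, and after shrinking $T$ once more, so does every member. Now $U\to X$ is a morphism of smooth varieties whose nonempty fibres all have dimension $\dim U-n$, and therefore it is flat.
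\end{proof}

\subsection{Cones of Curves}

\begin{cor}\label{cor:cones}
There are equalities $\Asm(X)=\BPF(X)=\Mov(X)$.
\end{cor}
\begin{proof}
Rational interior classes are dense in $\Mov(X)$, so by \ref{cor:flat} both $\Asm(X)$ and $\BPF(X)$ contain $\Mov(X)$. The reverse inclusions are known \cite{BDPP,FL}, and we recall the reason. Let $D$ be an effective divisor. If a family is flat over $X$, then its general member has no component in $D$, and so is non-negative on $D$. If $C$ is smooth with ample normal bundle, then the leading term of $D$ along $C$ is a nonzero section of $\mathrm{Sym}^j\cN_{C|X}^\vee\otimes\cO_C(D)$ for some $j\geq 0$, which forces $D\cdot C\geq 0$.
\end{proof}

\begin{cor}\label{cor:psef}
Let $Z\subset X$ be closed of codimension at least two. A class $D\in N^1(X)$ is pseudo-effective if and only if $D\cdot C\geq 0$ for every smooth irreducible projective curve $C\subset X\setminus Z$ with ample normal bundle.
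\end{cor}
\begin{proof}
These curves lie in $\Mov(X)$ by \ref{cor:cones}. By \ref{thm:main} with $\cW=\{Z\}$, the rays that they span are dense in it. Now dualise.
\end{proof}

\begin{cor}\label{cor:interior}
A rational class lies in the interior of $\Mov(X)$ if and only if a positive multiple of it is the class of a smooth irreducible curve that has ample normal bundle and is positive on every prime divisor.
\end{cor}
\begin{proof}
The direction ($\Leftarrow$) is Ottem's theorem \cite[Theorem 2]{Ottem}. The direction ($\Rightarrow$) follows from \ref{thm:main}, since an interior class is positive on every nonzero pseudo-effective class.
\end{proof}

\end{document}
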